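\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\s}{\mathbf s}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\arccosh}{\operatorname{arccosh}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{Boundary universality for half-space Airy line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

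\begin{document}

\begin{abstract}
We replace the boundary weight of the Pfaffian Schur process by a general short-range interaction between neighboring curves, periodic in the curve index, and determine the edge scaling limit of the resulting line ensemble. The limit, the centering and the scaling constants do not depend on the microscopic form of the interaction. In particular, the critical and pinned half-space Airy line ensembles, and the whole Baik--Rains phase diagram, persist under non-solvable boundary perturbations of any strength. We classify the limits and find infinitely many new ones. For every $k$ there is a limit whose curves meet the boundary in groups of $k$, at the points of the Airy$_\beta$ process with $\beta=k^2$. The GOE and GSE boundary laws are the cases $k=1$ and $k=2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{S1}

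Baik and Rains \cite{BR01} discovered that the boundary fluctuations of a half-space growth model can follow the GSE Tracy--Widom law, the GOE Tracy--Widom law or the Gaussian law, according to the strength of the boundary. This picture was extended to several points in \cite{BBCS,BBNV}, and half-space Gibbsian line ensembles were introduced in \cite{BCD}. Dimitrov and Yang \cite{DY} then constructed the \emph{half-space Airy line ensembles} $\A^{\mathrm{hs};\varpi}$, $\varpi\in\R$, as limits of critical Pfaffian Schur processes. The \emph{pinned} ensemble $\A^{\mathrm{hs};\infty}$ was constructed by Dimitrov, Serio and Yang \cite{DSY}, and Das, Dimitrov and Yang \cite{DDY} showed that it governs the non-critical processes.

These ensembles are meant to describe the effect of a boundary throughout the Kardar--Parisi--Zhang class. The convergence theorems in \cite{DY,DDY}, however, concern one special boundary weight, for which the process is Pfaffian \cite{BoR}. Two questions remain. Do the limits survive when the boundary is not solvable? Are they the only limits that a local boundary interaction can produce? {\bf We show that the answers are yes and no, respectively, and we classify the limits for a general class of boundary interactions.}

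\subsection{Boundary conditions for the Schur process}\label{S11}

Fix $q\in(0,1)$. Given a weight $W_N\geq0$ on partitions with at most $N$ parts, consider the probability measures
\begin{equation}\label{model}
\PP(\lambda^0,\dots,\lambda^M)\propto W_N(\lambda^0)\,s_{\lambda^1/\lambda^0}(q)\cdots s_{\lambda^M/\lambda^{M-1}}(q)\,s_{\lambda^M}(q,\dots,q),
\end{equation}
where the last Schur polynomial has $N$ arguments. They are consistent in $M$ by the skew Cauchy identity. The curves $t\mapsto\lambda_i^t$, extended to $t\in[0,\infty)$ by linear interpolation, are interlacing geometric walks, and $W_N$ describes how they interact at the origin. Put
\[
\sigma_q=\frac{q^{1/3}(1+q)^{1/3}}{1-q},\qquad f_q=\frac{q^{1/3}}{2(1+q)^{2/3}},\qquad \ell=\sigma_qN^{1/3},
\]
and define the scaled ensemble
\begin{equation}\label{scaled}
\A^N_i(t)=\ell^{-1}\left(\lambda_i^{tN^{2/3}/f_q}-\frac{2qN}{1-q}-\frac{q\,tN^{2/3}}{(1-q)f_q}\right)+t^2,\qquad i\in\N,\ t\geq0.
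\end{equation}
Weak convergence of line ensembles refers to locally uniform convergence in $C(\N\times[0,\infty))$.

The solvable weight is $\tau_\lambda(c)=c^{\lambda_1-\lambda_2+\lambda_3-\cdots}$. For this weight, \cite[Theorem 1.4 and Section 5.4]{DY} and \cite[Theorem 1.5(a)]{DDY} give
\begin{equation}\label{known}
\A^N\Rightarrow\A^{\mathrm{hs};\varpi}\ \text{ if }c=1-\varpi/\ell+o(1/\ell),\qquad \A^N\Rightarrow\A^{\mathrm{hs};\infty}\ \text{ if }c\in[0,1)\text{ is fixed}.
\end{equation}
The weight $\tau_\lambda(c)$ amounts to giving the walks, read backwards in time, the alternating jump parameters $q/c,qc,q/c,\dots$. In \cite[Section 1.3]{DY} it is proposed to study other sequences of jump parameters and to look for new limits.

We allow jump parameters of any period, and we add an interaction of arbitrary strength among neighboring curves. Pfaffian formulas are not available in this generality. The outcome is that each gap between consecutive curves is either \emph{bound}, and closes at the origin in the limit, or \emph{free}, and retains one real parameter. Everything else about $W_N$ is forgotten.

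Two bound groups of $k$ curves repel like the $k^2$-th power of their distance. This algebraic mechanism is familiar from Sinclair's work \cite{Si} on partition functions of $\beta$-ensembles with $\beta$ a perfect square. The difficulty is that at depth of order $N$ the curves are only a few lattice units apart. There the groups are not separated, and the interaction changes the free energy by order $N$. One must show that this moves the edge by $o(N^{1/3})$.

The closest universality result for lattice gases is that of Guionnet and Huang \cite{GH}. It relies on Nekrasov's equations, which require a specific product form of the interaction. For the solvable half-space limits, concentration was recently obtained by Huang and Yang \cite{HY} with the help of the Pfaffian kernels. Our estimates use neither tool.

\subsection{Main results}\label{S12}

For a partition $\lambda$ we write $g_i=\lambda_i-\lambda_{i+1}$.

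\begin{definition}\label{DefW}
Fix $p,r\in\N$ and $\kappa>0$. A \emph{short-range boundary weight} has the form
\begin{equation}\label{W}
W_N(\lambda)=e^{-\mathcal E(\lambda)},\qquad \mathcal E(\lambda)=\sum_{i=1}^N\big[\psi_i(g_i)+u_i(g_i,\dots,g_{i+r})\big],
\end{equation}
where $\psi_i$ and $u_i$ are $p$-periodic in $i$ and satisfy the following conditions.
\begin{enumerate}
\item The functions $u_i:\Z_{\geq0}^{r+1}\to\R$ are bounded and do not depend on $N$. For some $C$ and all $m\in\N$,
\begin{equation}\label{short}
|u_i(\vec g)-u_i(\vec g\,')|\leq Cm^{-\kappa}\quad\text{whenever }\min(\vec g,m)=\min(\vec g\,',m)\text{ coordinatewise}.
\end{equation}
\item We have $\psi_p\equiv0$, and every index is free or bound. An index $i$ is \emph{free} if $\psi_i(g)=s_i^Ng/\ell$ with $s_i^N\to s_i\in\R$. It is \emph{bound} if $\psi_i:\Z_{\geq0}\to[0,\infty]$ is a convex function independent of $N$, with $\psi_i(0)=0$ and $\psi_i\not\equiv0$. In that case we put $s_i^N=s_i=\infty$.
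\end{enumerate}
We call $\s=(s_i)_{i\geq1}$ the \emph{type} of the weight.
\end{definition}

Thus the types are the $p$-periodic sequences in $(-\infty,\infty]$ with $s_p=0$, for $p\in\N$, and we specify a type by listing one period. Condition \eqref{short} holds for every function of the gaps truncated at a fixed level. No smallness, convexity or monotonicity of $u_i$ is assumed. A simple example of type $(0)$ is $z^{\#\{i\,:\,g_i>0\}}$ for any $z>0$.

\begin{theorem}\label{T1}
For every type $\s$ there is a line ensemble $\A^\s$ on $[0,\infty)$ such that $\A^N\Rightarrow\A^\s$ for every $q\in(0,1)$ and every short-range boundary weight of type $\s$. The ensemble $2^{-1/2}(\A^\s_i(t)-t^2)$ has the Brownian Gibbs property on $(0,\infty)$.
\end{theorem}

To describe the limits, let $\gamma_i=-(3\pi i/2)^{2/3}$. Let $\X$ be the set of non-increasing real sequences $y$ with $y_i-\gamma_i\to0$, equipped with the supremum distance $\|y-y'\|$. Write $\Lambda_0^\beta<\Lambda_1^\beta<\cdots$ for the eigenvalues of the stochastic Airy operator of \cite{RRV}, so that $-\Lambda_0^\beta$ has the Tracy--Widom$_\beta$ law.

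\begin{theorem}\label{T2}
The ensembles $\A^\s$ have the following properties.
\begin{enumerate}
\item[(a)] The law $\nu^\s$ of $\A^\s(0)$ is carried by $\X$. There is a weakly continuous family of laws $(Q_y)_{y\in\X}$, independent of $\s$, such that $\A^\s$ has conditional law $Q_y$ given $\A^\s(0)=y$.
\item[(b)] If $\s\neq\s'$, then $\nu^\s\neq\nu^{\s'}$.
\item[(c)] For $\varpi\in(-\infty,\infty]$, the type $(\varpi,0)$ gives $\A^{\mathrm{hs};\varpi}$.
\item[(d)] For the type $\s=(\infty,\dots,\infty,0)$ of period $k\geq1$,
\[
\big(\A^\s_i(0)\big)_{i\geq1}\overset{d}{=}\big(-k^{2/3}\Lambda^{\beta}_{\lceil i/k\rceil-1}\big)_{i\geq1}\qquad\text{with }\beta=k^2.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For general $\s$, the law $\nu^\s$ is the limit of the explicit log-gases in Definition \ref{DefNu}, whose particles carry periodically arranged integer charges. The case $k=2$ of (d) agrees with \cite[Theorem 1.26]{DSY}.
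\end{remark}

We next consider fixed periodic jump parameters $q_i$, which correspond to the weight $\prod_i(q/q_i)^{\lambda_i}$. Now finitely many curves may leave the edge.

\begin{theorem}\label{T3}
Let $(q_i)$ be a positive $p$-periodic sequence with $q_1\cdots q_p=q^p$, and put $S_0=0$ and $S_i=\sum_{m\leq i}\log(q_m/q)$. Assume that $S_i>i\log q$ for $1\leq i\leq p$, so that the model is normalizable. Let $W_N$ be given by \eqref{W} with $\psi_i(g)=S_ig$ and any $u_i$ as in Definition \ref{DefW}(1). Let $j\geq0$ be the first index at which $S_i$ is minimal, and set $s_i=0$ if $S_{i+j}=S_j$ and $s_i=\infty$ otherwise. Then
\[
(\A^N_{i+j})_{i\geq1}\Rightarrow\A^\s .
\]
If $j\geq1$, there is $\vartheta>0$ such that $\PP\big(\lambda_j^0>(\tfrac{2q}{1-q}+\vartheta)N\big)\to1$.
\end{theorem}

For instance, if $q_1>\cdots>q_p$, then $j=0$ and the top curve has Tracy--Widom fluctuations with $\beta=p^2$ at the origin. Alternating parameters give the universality of the Baik--Rains transition.

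\begin{corollary}\label{Cor}
Let $W_N(\lambda)=\tau_\lambda(c)\exp\big(-\sum_{i\leq N}u_i(g_i,\dots,g_{i+r})\big)$ with any periodic $u_i$ as in Definition \ref{DefW}(1). Then both limits in \eqref{known} hold. If $c\in(1,1/q)$ is fixed, then $(\A^N_{i+1})_{i\geq1}\Rightarrow\A^{\mathrm{hs};\infty}$ and
\begin{equation}\label{BM}
\frac{\lambda_1^{tN}-\mathsf CN-\mathsf ptN}{\sqrt{\mathsf p(1+\mathsf p)N}}\Rightarrow B_{\mathsf T-t}\quad\text{in }C([0,\mathsf T)).
\end{equation}
Here $B$ is a standard Brownian motion, $\mathsf p=\frac q{c-q}$, $\mathsf C=\frac{q(c^2-2qc+1)}{(c-q)(1-qc)}$ and $\mathsf T=\frac{(c-q)^2}{(1-qc)^2}-1$.
\end{corollary}

\begin{remark}
Our results concern universality with respect to the boundary interaction of the line ensemble. Away from the origin the curves keep the Schur weights. Last passage percolation with non-geometric diagonal weights is not of the form \eqref{model}, and we make no claim about it.
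\end{remark}

\subsection{Ideas behind the proofs and paper outline}\label{S13}

The partition $\lambda^0$ is a lattice log-gas. In Section \ref{S2} we prove that its counting function is within $O(\log^2N)$ of an equilibrium profile that does not depend on $W_N$. Moving $p$ suitably aligned particles into $p$ consecutive holes increases $\mathcal E$ by at most a constant, however far they travel. In a typical configuration no such move gains more than a power of $N$. This yields approximate Euler--Lagrange inequalities for the configuration itself, and the maximum principle turns them into rigidity. Related particle moves and maximum principles appear for Coulomb gases in \cite{AR,Th}, and the passage from potentials to discrepancy is classical \cite{Bl}.

In Section \ref{S3} we condition on all but the top $K$ particles, as in \cite{BEY,GH}. By rigidity, the remaining particles act like a fixed background up to a translation of size $K^{-1/4}$. After the short-range terms have been removed, a monotone coupling compares the top particles with an explicit measure $\nu_K^\s$. The combination of rigidity and monotonicity is in the spirit of \cite{AH}. Since many values of $K$ can be used for the same $N$, the measures $\nu_K^\s$ form a Cauchy sequence; compare the construction in \cite{La}.

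In Section \ref{S4} we observe that the Markov chain $t\mapsto\lambda^t$ is a contraction in the supremum norm, and that $\A^{\mathrm{hs};0}(0)$ has full support in $\X$. Hence every boundary configuration can be imitated by conditioning the solvable model on an event of positive limiting probability. This proves convergence of the whole ensemble without a separate tightness argument. The laws $Q_y$ are akin to the Airy dynamics from deterministic data studied in \cite{KT}. Section \ref{S5} treats curves that leave the edge.

Throughout, $N$ is large and $C$ denotes constants that may depend on $q$ and on the weight. They depend on the free parameters $s_i^N$ only through a bound on their absolute values. We write $d$ for the Prokhorov distance. On $C(\N\times[0,\infty))$ we use a complete metric that is bounded by the supremum distance.

\section{Rigidity at the boundary}\label{S2}

In this section we prove Proposition \ref{Rigid}. We only assume that the $u_i$ are bounded, that $\psi_p\equiv0$, that each $\psi_i$ is either bound or linear with slope in $[-C,C]$, and that
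\begin{equation}\label{tail}
W_N(\lambda)q^{|\lambda|}\leq e^{CN-\lambda_1/C}.
\end{equation}
Since $|\lambda|=\sum ig_i$ and $\lambda_1=\sum g_i$, this covers both Definition \ref{DefW} and Theorem \ref{T3}. Note that a bound $\psi_i$ is non-decreasing and superadditive, and satisfies $\psi_i(g)\geq g/C-C$.

\subsection{Particles and the equilibrium measure}

Let $x_i=\lambda_i^0+N-i$ and $X=\{x_1>\dots>x_N\}\subset\Z_{\geq0}$. By Weyl's dimension formula,
\begin{equation}\label{gas}
\PP(X)\propto e^{-\mathcal E(X)}\prod_{i<j}(x_i-x_j)\prod_iq^{x_i}.
\end{equation}
We call the elements of $\Z_{\geq0}\setminus X$ \emph{holes}. Then $g_i$ counts the holes between $x_{i+1}$ and $x_i$, where $x_{N+1}=-1$. We define $\mathcal E$ by \eqref{W} for sets of any cardinality.

The equilibrium measure is that of the Meixner ensemble \cite{Jo}, and we derive the facts that we need. Put
\[
\sa=\frac{1-q}{1+q},\quad\sbb=\frac{1+q}{1-q},\quad h(z)=\frac{1+q^2}{2q}-\frac{1-q^2}{2qz},\quad G(z)=-\log q-\arccosh h(z).
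\]
The function $h$ preserves the upper half-plane, so $-\pi<\operatorname{Im}G<0$ there. Also $G(z)\sim1/z$ at infinity, $h(\sa)=-1$ and $h(\sbb)=1$. Hence $G(z)=\int\rho(v)(z-v)^{-1}dv$ for the probability density $\rho$ that equals $1$ on $(0,\sa)$, equals $\pi^{-1}\arccos h$ on $[\sa,\sbb]$, and vanishes elsewhere. The potential
\[
V(x)=x\log q+\int\log|x-v|\,\rho(v)\,dv\qquad\text{satisfies}\qquad V'(x)=-\operatorname{Re}\arccosh h(x).
\]
In particular, $V$ is non-increasing, and it is constant on $[\sa,\sbb]$.

We write $\log_+=\max(\log,0)$ and define
\[
U_X(x)=x\log q+\sum_i\log_+|x-x_i|,\qquad\disc(X)=\sup_{x\in\R}\Big|\#\{i:x_i\geq x\}-\int_x^\infty\rho(v/N)\,dv\Big|.
\]

\begin{proposition}\label{Rigid}
With probability at least $1-1/N$ we have $x_1\leq N^3$, $\disc(X)\leq C\log^2N$ and
\begin{equation}\label{potential}
|U_X(x)-N\log N-NV(x/N)|\leq C\log N\quad\text{for all integers }x\in[0,N^3].
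\end{equation}
\end{proposition}

\subsection{Exchange moves}

Among the indices in $\{1,\dots,p\}$ with linear $\psi_i$, let $i_0$ have the least slope. This slope is at most $0$, so $\psi_{i_0}\leq\psi_i$ for every $i$. A \emph{block} is a set $\{x_{i+1},\dots,x_{i+p}\}\subset X$ with $i\geq1$ and $i\equiv i_0\pmod p$. A \emph{slot} is a set of $p$ holes that are consecutive in the list of all holes. A block and a slot are \emph{separated} if their convex hulls are disjoint.

\begin{lemma}\label{Exchange}
If a block $B$ and a slot $Y$ are separated, then $\mathcal E((X\setminus B)\cup Y)\leq\mathcal E(X)+C$.
\end{lemma}

\begin{proof}
We first add $Y$. Regard the holes above $x_1$ as gap number $0$, which has no cost. Suppose that $\max Y$ lies in gap $j$ and $\min Y$ lies in gap $j'\geq j$. In $X\cup Y$, gap $j$ has some length $g^+$, gaps $j+1,\dots,j'+p-1$ vanish, and gap $j'+p$ has some length $g^-$. Earlier gaps are unchanged, and later gaps have their indices increased by $p$.

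If $j<j'$, then $g^+$ and $g^-$ are obtained by decreasing $g_j$ and $g_{j'}$ by at most $p$, and the old gaps strictly between $j$ and $j'$ have total length at most $p$. If $j=j'\geq1$, then $g^++g^-=g_j-p$. In both cases the bound terms do not increase, by monotonicity and superadditivity, and the linear terms change by $O(1)$. If $j=j'=0$, the new gap costs $\psi_p(g^-)=0$.

The $u$-terms with index below $j-r$ are unchanged. The old terms with index above $j'$ reappear with index increased by $p$. In the range between, all but $O(pr)$ of the old and new terms are evaluated at the zero vector, and these cancel index by index up to $O(pr)$ terms. So $\mathcal E(X\cup Y)\leq\mathcal E(X)+C$.

By separation, $B$ is a block of $X\cup Y$. Removing it merges $p+1$ consecutive gaps into a single gap, whose index is congruent to $i_0$ and whose length is their sum plus $p$. Later indices decrease by $p$. The sum of the $\psi$-terms does not increase, because $\psi_{i_0}$ is linear, non-positive and below every $\psi_i$. Only $O(p+r)$ of the $u$-terms change.
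\end{proof}

\subsection{Proof of Proposition \ref{Rigid}}

The proof has four steps.

\step1 We derive the approximate Euler--Lagrange inequalities. The empty partition has weight at least $e^{-CN}$. There are at most $(n+1)^N$ partitions with $\lambda_1=n$, and each has $s_\lambda(1,\dots,1)\leq(n+N)^{N^2}$. So \eqref{tail} gives $\PP(x_1>N^3)\leq e^{-N}$.

For fixed $p$-element sets $B,Y\subset[0,N^3]\cap\Z$, the map $X\mapsto X'=(X\setminus B)\cup Y$ is injective on configurations that contain $B$ and avoid $Y$. Those with $\PP(X')>N^{7p+2}\PP(X)$ therefore have total probability at most $N^{-7p-2}$. By a union bound, with probability at least $1-1/N$ we have $x_1\leq N^3$ and no pair $(B,Y)$ gains this much. We fix such an $X$, and the rest of the proof is deterministic.

The logarithm of the two products in \eqref{gas} changes by $\sum_YU_X-\sum_BU_X+O(\log N)$ when $X$ is replaced by $X'$. So Lemma \ref{Exchange} gives
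\begin{equation}\label{EL}
\min_YU_X\leq\max_BU_X+C\log N
\end{equation}
for every block $B$ and every slot $Y\subset[0,N^3]$ separated from it.

Divide the holes in $[0,\sbb N]$ into disjoint slots, starting from the bottom and leaving fewer than $p$ holes over. From now on only these slots are used. Let $\mathsf L$ be the second smallest of the numbers $\max_BU_X$, counted with multiplicity. At most one slot has a convex hull that meets the hulls of two given blocks. Hence, apart from one block and one slot,
\begin{equation}\label{level}
\max_BU_X\geq\mathsf L,\qquad\min_YU_X\leq\mathsf L+C\log N.
\end{equation}
Call the blocks and slots that satisfy \eqref{level} \emph{good}. Since $\sa<1<\sbb$, there are good slots, and there are good blocks contained in $(\sa N-1,\infty)$.

\step2 Let $\omega$ be a non-zero signed measure on $[0,N^3]\cap\Z$ with total mass zero and atoms of size $O(1)$. For $z\in\mathbb C$ put $P_\omega(z)=\sum_x\omega(x)\log_+|z-x|$. We record three facts.

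First, $P_\omega$ is Lipschitz with constant $C\log N$ and tends to $0$ at infinity. Second, summation by parts shows that changing the distribution function of $\omega$ by $O(1)$ changes $P_\omega$ by $O(\log N)$. Third, $P_\omega$ is subharmonic on the Riemann sphere outside the closed unit discs centered at the negative atoms. By the maximum principle and the Lipschitz bound,
\begin{equation}\label{maxp}
\sup_{\mathbb C}P_\omega\leq\max_{x:\,\omega(x)<0}P_\omega(x)+C\log N.
\end{equation}

\step3 Let $\mathsf m(x)=\int_x^{x+1}\rho(v/N)\,dv\in[0,1]$ and $\omega=\mathbf 1_X-\mathsf m$. Comparing a sum with an integral gives
\begin{equation}\label{PU}
P_\omega(x)=U_X(x)-N\log N-NV(x/N)+O(\log N)\quad\text{for integers }x\in[0,N^3].
\end{equation}
Put $\mathsf L_0=N\log N+NV(\sbb)$.

The negative atoms of $\omega$ lie at holes in $[0,\sbb N]$, where $V(x/N)\geq V(\sbb)$. In each good slot, move all the negative mass to a point of the slot that minimizes $U_X$. The remaining negative mass is at most $2p$, and we move it to one of these points. The distribution function changes by $O(1)$. Applying \eqref{maxp} to the new measure and using \eqref{level} and \eqref{PU}, we obtain
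\[
\sup P_\omega\leq\mathsf L-\mathsf L_0+C\log N.
\]

The positive atoms lie at particles $x>\sa N-1$, where $NV(x/N)\leq NV(\sbb)+C$. In each good block contained in this range, move all the positive mass to a point that maximizes $U_X$. The remaining positive mass is at most $4p$, and we move it to one of these points. The same argument applied to $-\omega$ gives
\[
\inf P_\omega\geq\mathsf L-\mathsf L_0-C\log N.
\]
As $P_\omega$ vanishes at infinity, the two bounds force $|\mathsf L-\mathsf L_0|\leq C\log N$. Thus $|P_\omega|\leq C\log N$ on $\mathbb C$, which proves \eqref{potential}.

\step4 In the upper half-plane let $\Omega(z)=\sum_x\omega(x)\log(z-x)$. Its real part is $P_\omega$ when $\operatorname{Im}z\geq1$. The gradient estimate for harmonic functions gives $|\Omega'(z)|\leq C\log N/\operatorname{Im}z$ for $\operatorname{Im}z\geq2$. If $v\in[-1,N^3+1]$ is a half-integer, then $|\Omega'(v+\mathrm it)|\leq C\log N$ for all $t\geq0$, and $|\Omega(v+\mathrm iN^5)|\leq1$. Integrating along the vertical line,
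\[
\pi|\omega((v,\infty))|=|\operatorname{Im}\Omega(v+\mathrm i0)|\leq C\log^2N.
\]
This bounds $\disc(X)$ and completes the proof. \qed

\section{The limiting boundary law}\label{S3}

In this section we construct $\nu^\s$ and prove that $\lambda^0$ converges to it in the supremum norm. The precise statement is Proposition \ref{Boundary}.

\subsection{Monotone coupling}

For probability mass functions $f,g$ on $\Z^n$, write $f\preceq g$ if
\[
f(x)g(x')\leq f(x\wedge x')g(x\vee x')\quad\text{for all }x,x'.
\]
We call a non-negative function log-supermodular if it satisfies this inequality with itself. A product of log-concave functions of differences of coordinates and of arbitrary functions of single coordinates is log-supermodular. Let $Z(f)$ be the sample from $f$ obtained by drawing the coordinates in order, by the quantile method, from a fixed sequence of independent uniform variables. The following is a standard consequence of the four functions theorem \cite{AD}; see also \cite{KR}.

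\begin{lemma}\label{Coupling}
If $f\preceq g$, then $Z(f)\leq Z(g)$. In particular, if $e\in\Z_{\geq0}$ and $f(\cdot+e\mathbf 1)\preceq g\preceq f(\cdot-e\mathbf 1)$, then $\|Z(f)-Z(g)\|\leq e$.
\end{lemma}

\begin{proof}
The four functions theorem says that if non-negative functions satisfy $f_1(x)f_2(x')\leq f_3(x\wedge x')f_4(x\vee x')$, then $\sum f_1\sum f_2\leq\sum f_3\sum f_4$. Applied to the last $n-m$ coordinates, it shows that the marginals on the first $m$ coordinates satisfy $f^{(m)}\preceq g^{(m)}$. Given ordered values of the first $m-1$ coordinates, the conditional laws of the next one are then in likelihood ratio order, so their quantiles are ordered. Induction gives the first claim. The second follows because $Z$ commutes with translations.
\end{proof}

\subsection{The exterior field}

We pass to edge coordinates $y_i=(x_i-\sbb N)/\ell$, so that $\A_i^N(0)=y_i+i/\ell$. The equilibrium density at $y=-t<0$ is $\rho_N(t)=\ell\rho(\sbb-\ell t/N)$. Since $h'(\sbb)=1/(2\sigma_q^3)$ and $G(\sbb)=-\log q$, we have
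\begin{equation}\label{rhoN}
|\rho_N(t)-\sqrt t/\pi|\leq C\sqrt t\min(1,tN^{-2/3})\quad\text{for }t>0,
\end{equation}
and $\int_0^\infty\rho_N(t)t^{-1}dt=-\ell\log q$.

Let $\delta=\min(1/50,\kappa/12)$. We call $K\in p\N$ \emph{admissible} if $N^{\delta/4}\leq K\leq N^\delta$. We put $R=-\gamma_K$, so that $\int_0^R\sqrt t\,dt/\pi=K$, and
\[
[y]_K=(y_1,\dots,y_K,\gamma_{K+1},\gamma_{K+2},\dots).
\]
This sequence lies in the Polish space $\gamma+c_0$, where $c_0$ is the space of null sequences. The set $\X$ is closed in this space.

The force exerted by an ideal exterior below $-R$ is
\[
F_R(x)=-\frac{2\sqrt R}\pi-\frac x\pi\int_R^\infty\frac{dt}{\sqrt t\,(x+t)},\qquad x>-R.
\]
It satisfies
\begin{equation}\label{FR}
-F_R'(x)=\frac1\pi\int_R^\infty\frac{\sqrt t\,dt}{(x+t)^2}\geq\frac{\sqrt R}{\pi(x+R)},\qquad F_R(x)\geq-\frac{2\sqrt R}\pi-\sqrt{x_+}.
\end{equation}
We define the log-concave function $w_R(x)=\exp(\int_0^xF_R)\mathbf 1\{-R\leq x\leq K^3\}$.

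\begin{definition}\label{DefNu}
Fix a type $\s$ and $K\in p\N$. Cut $\{1,\dots,K\}$ after each free index, to obtain $n$ \emph{clusters}, and let $\alpha(i)$ be the number of the cluster containing $i$. For $z\in\R^n$, $o\in\R^K$ and $\eta\in\R$, put $y_i=z_{\alpha(i)}+o_i$ and
\[
J(z,o,\eta)=\prod_{\alpha(i)<\alpha(j)}(y_i-y_j)_+\prod_{i<K\text{ free}}e^{-s_i(y_i-y_{i+1})}\mathbf 1\{y_i-y_{i+1}\geq\eta\}.
\]
Set $H(z,o,\eta)=J(z,o,\eta)\prod_{i\leq K}w_R(y_i)$. We let $\nu_K^\s$ be the law on $\X$ of the sequence $(z_{\alpha(1)},\dots,z_{\alpha(K)},\gamma_{K+1},\dots)$ when $z$ has density proportional to $H(z,0,0)$.
\end{definition}

The next lemma shows that a rigid exterior differs from the ideal one by at most a small translation. We state it for a general density and a general external force $E$. For \eqref{gas} one takes $E\equiv\ell\log q$.

\begin{lemma}\label{Field}
Let $K$ be admissible, $D=K^{1/25}$ and $\varepsilon\in[K^{-1/4},2K^{-1/4}]$. Let $\rho_N\geq0$ have mass $N$ and satisfy \eqref{rhoN}. Let $E:\R\to[-\infty,\infty)$ be non-increasing, with
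\[
\Big|E(x)+\int_0^\infty\rho_N(t)t^{-1}dt\Big|\leq CK^3N^{-1/3}\quad\text{for }|x|\leq2K^3.
\]
Suppose that $y_1\geq\dots\geq y_N$ satisfy $|\#\{i:y_i\geq-t\}-\int_0^t\rho_N|\leq D$ for all $t\geq0$. Then $|y_{K+1}+R|\leq\varepsilon/8$, and $F(x)=E(x)+\sum_{j>K}(x-y_j)^{-1}$ satisfies
\begin{equation}\label{sandwich}
F(x)\geq F_R(x+\varepsilon)\ \text{ on }(y_{K+1},K^3+1],\qquad F(x)\leq F_R(x-\varepsilon)\ \text{ on }(-R+\varepsilon,K^3+1].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rhoN}, $\int_0^R\rho_N=K+O(1)$. Each of the intervals $[R-\varepsilon/8,R]$ and $[R,R+\varepsilon/8]$ has $\rho_N$-mass of order $\varepsilon\sqrt R\asymp K^{1/12}$, which is much larger than $D$. This locates $y_{K+1}$.

The functions $\#\{j>K:y_j\geq-t\}$ and $\int_R^{\max(t,R)}\rho_N$ differ by at most $2D$, and both vanish for $t<R-\varepsilon/8$. Let $-R+\varepsilon/4\leq x\leq2K^3$. Integration by parts gives
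\[
\Big|\sum_{j>K}\frac1{x-y_j}-\int_R^\infty\frac{\rho_N(t)\,dt}{x+t}\Big|\leq\frac{4D}{x+R}.
\]
By the assumption on $E$,
\[
E(x)+\int_R^\infty\frac{\rho_N(t)\,dt}{x+t}=-\int_0^R\frac{\rho_N(t)\,dt}t-x\int_R^\infty\frac{\rho_N(t)\,dt}{t(x+t)}+O(K^3N^{-1/3}).
\]
Replacing $\rho_N(t)$ by $\sqrt t/\pi$ turns the two integral terms into $F_R(x)$. Since $x+t\geq\varepsilon t/(4R)$ for $t\geq R$, the error is $O(K^4N^{-1/3})$ by \eqref{rhoN}. Therefore $|F(x)-F_R(x)|\leq CD/(x+R)$ in this range.

The upper bound in \eqref{sandwich} now follows from \eqref{FR}, because $\varepsilon\sqrt R/D\to\infty$. For the lower bound put $x'=x+\varepsilon/2\geq-R+\varepsilon/4$. The monotonicity of $F$ and \eqref{FR} give $F(x)\geq F(x')\geq F_R(x')-CD/(x'+R)\geq F_R(x'+\varepsilon/2)$.
\end{proof}

\subsection{Comparison with the ideal measure}

\begin{proposition}\label{Compare}
For a short-range boundary weight and admissible $K$,
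\[
d\big(\operatorname{Law}([y]_K),\nu_K^{\s^N}\big)\leq CK^{-1/4}.
\]
\end{proposition}

\begin{proof}
Take $\varepsilon\in[K^{-1/4},2K^{-1/4}]\cap\ell^{-1}\Z$, and condition on $y_{K+1},\dots,y_N$. The conclusions of Lemma \ref{Field} involve only these points. By Proposition \ref{Rigid} they hold with probability at least $1-1/N$, and we assume them. The conditional law $\pi$ of the lattice points $y_1>\dots>y_K>y_{K+1}$ has weight
\begin{equation}\label{local}
\prod_{i<j\leq K}(y_i-y_j)\cdot\exp\Big(\sum_{i\leq K}\big[\Phi(y_i)-\psi_i(g_i)-u_i(g_i,\dots,g_{i+r})\big]\Big),\qquad\Phi(x)=\int_0^xF.
\end{equation}
The function $\Phi$ is concave. By \eqref{FR} and \eqref{sandwich},
\begin{equation}\label{Fbounds}
-\sqrt R\leq F(0)\leq-\sqrt R/2,\qquad F(x)\geq-C(\sqrt R+\sqrt{x_+})\ \text{ on }(y_{K+1},K^3+1].
\end{equation}

\step1 We show that the top particle and the bound gaps are not too large. Let $\Theta=(y_1)_++\sum_{i\leq K\text{ bound}}g_i$. Concavity gives $\sum\Phi(y_i)\leq F(0)\sum y_i\leq CK^2-\frac12\sqrt R\,(y_1)_+$. The free $\psi$-terms have total size at most $C(y_1-y_{K+1})$. So \eqref{local} is at most
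\[
(R+1+\Theta)^{K^2}\exp(CK^2-\Theta/C).
\]
On the other hand, $K$ consecutive lattice sites in $[0,1]$ have weight at least $\ell^{-K^2}e^{-CK^2}$, because $\psi_K\equiv0$. At most $(\ell(R+a+3))^K$ configurations have $\Theta\leq a+1$. Since $K/\log N\to\infty$,
\[
\pi(\Theta>K^3)\leq\sum_{a\geq K^3}\exp\big(CK^2\log(Na)-a/C\big)\leq e^{-K}.
\]

\step2 We show that the free gaps are long. Let $m=\lfloor N^{1/6}\rfloor$, and let $i\leq K$ be free. Take a configuration with $y_1\leq K^3$ and $g_i\leq m$, and raise $y_1,\dots,y_i$ by $a/\ell$, where $a$ is an integer in $[0,\ell K^{-3}]$. The product in \eqref{local} does not decrease. The exponent decreases by at most $C$, by \eqref{Fbounds} and because $g_i$ enters at most $r+1$ of the $u$-terms. Each resulting configuration arises from at most $m+1$ pairs of an original configuration and a value of $a$. Hence
\[
\pi(g_i\leq m,\ y_1\leq K^3)\leq CmK^3/\ell.
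\]
Together with Step 1, this shows that with $\pi$-probability at least $1-C/K$ we have $y_1\leq K^3$, the bound gaps sum to at most $K^3$, and all free gaps exceed $m$. Here only gaps of index at most $K$ are meant.

\step3 Condition on this event and on the values of the bound gaps. By \eqref{short}, the sum of the $u$-terms now varies by at most $CKm^{-\kappa}\leq C/K$. We drop it, at a cost of $C/K$ in total variation.

Let $z_\alpha$ be the position of the lowest particle of cluster $\alpha$. Then $y_i=z_{\alpha(i)}+o_i$ with fixed offsets $0\leq o_i\leq2K^3/\ell$. With $\eta=(m+2)/\ell$, the law $\pi'$ of $z$ is proportional to
\[
J(z,o,\eta)\prod_{i\leq K}w(y_i),\qquad w(x)=e^{\Phi(x)}\mathbf 1\{y_{K+1}+\eta\leq x\leq K^3\},
\]
where $J$ is formed with $\s^N$. Let $\pi^0$ be the law on the same lattice proportional to $H(z,o,\eta)$.

The function $J(\cdot,o,\eta)$ is log-supermodular and invariant under translations by multiples of $\mathbf 1$. The functions $w_R(\cdot+\varepsilon)$, $w$ and $w_R(\cdot-\varepsilon)$ increase in likelihood ratio order: the endpoints of their supports are ordered, and \eqref{sandwich} orders their logarithmic derivatives. Thus $\pi^0(\cdot+\varepsilon\mathbf 1)\preceq\pi'\preceq\pi^0(\cdot-\varepsilon\mathbf 1)$. Lemma \ref{Coupling} couples $\pi'$ and $\pi^0$ within distance $\varepsilon$.

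\step4 It remains to remove the lattice, the offsets and $\eta$. The function $H$ is jointly log-concave in $(z,o,\eta)$, and $H\leq e^{K^5}$ everywhere. Put $z^*_\alpha=(n-\alpha)/K$. On the cube of radius $1/(8K)$ around $(z^*,0,0)$ we have $H\geq e^{-K^5}$.

Let $\zeta\leq CN^{-1/6}$ bound $1/\ell$, $\eta$ and all the $o_i$, and put $\theta=8K\zeta$. Write $\xi=(z,0,0)$ and $\xi^*=(z^*,0,0)$. For any vector $v$ with $\|v\|\leq\zeta$,
\begin{align*}
(1-\theta)\xi+\theta\xi^*&=(1-\theta)(\xi+v)+\theta\big(\xi^*-(1-\theta)v/\theta\big),\\
\xi+v&=(1-\theta)\frac{\xi-\theta\xi^*}{1-\theta}+\theta(\xi^*+v/\theta).
\end{align*}
The last point in each line lies in the cube. Log-concavity therefore gives
\[
e^{-2\theta K^5}H\Big(\frac{\xi-\theta\xi^*}{1-\theta}\Big)\leq H(\xi+v)\leq e^{2\theta K^5}H\big((1-\theta)\xi+\theta\xi^*\big).
\]
The integrals in $z$ of both outer expressions equal $(1+O(\theta K^5))\int H(z,0,0)\,dz$. These expressions enclose both $H(z,0,0)$ and $H(\lfloor z\rfloor,o,\eta)$, where $\lfloor z\rfloor$ denotes rounding down to the lattice. After normalization, the last two functions are thus within $C\theta K^5\leq C/K$ in total variation. Rounding a sample from the second one gives a sample from $\pi^0$. Rounding and adding the offsets move each coordinate by at most $2\zeta$. Summing the errors proves the proposition.
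\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{Boundary}
For every type $\s$, the measures $\nu_K^\s$ converge weakly to a probability measure $\nu^\s$ on $\X$. For every short-range boundary weight of type $\s$ and every admissible sequence $K=K_N$, we have $[y]_{K}\Rightarrow\nu^\s$ in $\gamma+c_0$.
\end{proposition}

\begin{proof}
Let $K\leq K'\leq K^2$ be large multiples of $p$. Both are admissible for $N=\lceil K^{2/\delta}\rceil$. Consider any weight with $\s^N=\s$. On the event in Proposition \ref{Rigid}, \eqref{rhoN} gives $|y_i-\gamma_i|\leq K^{-1/4}$ for $K<i\leq K'$. Applying Proposition \ref{Compare} with $K$ and with $K'$, we get $d(\nu_K^\s,\nu_{K'}^\s)\leq CK^{-1/4}$. Summing along $K,K^2,K^4,\dots$ extends this to all multiples $K'\geq K$ of $p$. By completeness there is a limit $\nu^\s$, with $d(\nu_K^\s,\nu^\s)\leq CK^{-1/4}$.

This bound is locally uniform in the finite entries of $\s$, and each $\nu_K^\s$ is continuous in them. Hence $\nu_{K_N}^{\s^N}\to\nu^\s$, and Proposition \ref{Compare} gives the second claim.
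\end{proof}

\section{Convergence of the line ensembles}\label{S4}

In this section we construct the laws $Q_y$ and prove Theorems \ref{T1} and \ref{T2}. We fix an admissible sequence $K=K_N$.

\subsection{Evolution from a given boundary configuration}

By the skew Cauchy identity, $(\lambda^t)_{t\in\Z_{\geq0}}$ is a Markov chain whose kernel does not depend on $W_N$:
\begin{equation}\label{kernel}
P(\lambda,\mu)=(1-q^2)^Nq^{2|\mu|-2|\lambda|}\prod_{i<j\leq N}\frac{\mu_i-\mu_j+j-i}{\lambda_i-\lambda_j+j-i}\prod_{i\leq N}\mathbf 1\{\lambda_i\leq\mu_i\leq\lambda_{i-1}\}.
\end{equation}
Here $\lambda_0=\infty$, and the formula also makes sense for negative parts. Let $Q^N_\lambda$ be the law of \eqref{scaled} when $\lambda^0=\lambda$.

\begin{lemma}\label{Contract}
Two copies of the chain can be coupled so that $\|\lambda^t-\tilde\lambda^t\|\leq\|\lambda^0-\tilde\lambda^0\|$ for all $t$.
\end{lemma}

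\begin{proof}
The Vandermonde factor is log-supermodular in $\mu$, and the endpoints of the intervals in \eqref{kernel} increase with $\lambda$. So $\lambda\leq\tilde\lambda$ implies $P(\lambda,\cdot)\preceq P(\tilde\lambda,\cdot)$. The kernel also commutes with translation by $\mathbf 1$. Now apply Lemma \ref{Coupling} at each step.
\end{proof}

Call a partition \emph{rigid} if its particles satisfy $\disc(X)\leq\log^3N$. The density $\rho_N$ is non-decreasing on $(0,\sbb N/\ell)$, so it is at least $\sqrt R/C$ on $[R/2,\sbb N/\ell)$. Two rigid partitions therefore satisfy $|y_i-\tilde y_i|\leq K^{-1/4}$ for all $K<i\leq N$. By Lemma \ref{Contract}, they satisfy
\begin{equation}\label{Lip}
d(Q^N_\lambda,Q^N_{\tilde\lambda})\leq\ell^{-1}\|\lambda-\tilde\lambda\|\leq\|[y]_K-[\tilde y]_K\|+K^{-1/4}.
\end{equation}

Let $\A=\A^{\mathrm{hs};0}$, which by \eqref{known} is the limit for $W_N\equiv1$. For this weight the pair $([y]_K,\A^N)$ is tight by Proposition \ref{Boundary}, and $\A_i^N(0)-y_i\to0$ for each $i$. Hence $\A(0)\in\X$ almost surely and
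\begin{equation}\label{joint}
([y]_K,\A^N)\Rightarrow(\A(0),\A)\qquad\text{when }W_N\equiv1.
\end{equation}

\begin{lemma}\label{Support}
For every $v\in\X$ and $\epsilon>0$ we have $\PP(\|\A(0)-v\|<\epsilon)>0$.
\end{lemma}

\begin{proof}
Since $\A(0)-v\in c_0$, there is $n$ such that the event $\sup_{i>n}|\A_i(0)-v_i|<\epsilon/2$ has positive probability. Choose $z_1>\dots>z_n$ with $z_i-v_i\in(\epsilon/2,\epsilon)$. On this event, $z_n>\A_{n+1}(0)$.

We use the half-space Brownian Gibbs property \cite[Theorem 1.4]{DY}. Given everything else, the top $n$ curves of $2^{-1/2}(\A(t)-t^2)$ on $[0,1]$ are Brownian motions run backwards from time $1$, conditioned to avoid each other and the next curve. There are continuous avoiding paths that end at $2^{-1/2}z$. As Wiener measure has full support, every neighborhood of $z$ has positive conditional probability.
\end{proof}

We write $\lambda(N)\leadsto v$ if $\lambda(N)$ is rigid for large $N$ and its sequence $[y]_K$ converges to $v$ in norm.

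\begin{proposition}\label{Kernel}
There are laws $Q_v$, $v\in\X$, determined by the law of $\A$, such that $Q^N_{\lambda(N)}\Rightarrow Q_v$ whenever $\lambda(N)\leadsto v$. They satisfy $d(Q_v,Q_{v'})\leq\|v-v'\|$, and under $Q_v$ the value at time $0$ is $v$.
\end{proposition}

\begin{proof}
Fix $v$, and consider those $\epsilon>0$ for which $\PP(\|\A(0)-v\|=\epsilon)=0$. By Lemma \ref{Support} we may define $Q_{v,\epsilon}$ as the law of $\A$ conditioned on $\|\A(0)-v\|<\epsilon$. In the model with $W_N\equiv1$, let $B_N$ be the event that $\lambda^0$ is rigid and $\|[y]_K-v\|<\epsilon$. By \eqref{joint} and Proposition \ref{Rigid}, $\PP(B_N)$ has a positive limit and $\PP(\A^N\in\cdot\mid B_N)\Rightarrow Q_{v,\epsilon}$. In particular, a diagonal argument shows that sequences $\lambda(N)\leadsto v$ exist.

The law of $\A^N$ given $B_N$ is a mixture of the laws $Q^N_{\tilde\lambda}$ with $\tilde\lambda\in B_N$. For any $\lambda(N)\leadsto v$, \eqref{Lip} therefore gives
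\[
\limsup_{N\to\infty}d(Q^N_{\lambda(N)},Q_{v,\epsilon})\leq\epsilon.
\]
So $Q^N_{\lambda(N)}$ is a Cauchy sequence, and its limit is $Q_v=\lim_{\epsilon\to0}Q_{v,\epsilon}$. The last two claims follow from \eqref{Lip} and from the definition of $Q_{v,\epsilon}$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $\A^\s$ have law $\int Q_v\,\nu^\s(dv)$. This law depends only on $\s$. Take a short-range weight of type $\s$. By Propositions \ref{Rigid} and \ref{Boundary} and Skorokhod's representation theorem, we can realize the partitions $\lambda^0(N)$ on one space so that $\lambda^0(N)\leadsto Y$ almost surely, with $Y\sim\nu^\s$. Proposition \ref{Kernel} and bounded convergence give $\A^N\Rightarrow\A^\s$.

On interlacing sequences, the weight \eqref{model} depends only on $\lambda^0$ and $\lambda^M$. So any set of consecutive curves on an interval is uniformly distributed given its boundary data; this is the interlacing Gibbs property. By \cite[Theorem 5.1]{Di}, as recalled in \cite[Remark 4.3]{DY}, diffusively scaled ensembles with this property and with tight one-point marginals have Brownian Gibbs subsequential limits on the open interval. This proves the last assertion, with the same normalization as in \cite[Section 5.4]{DY}. \qed

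\subsection{Proof of Theorem \ref{T2}}

Part (a) follows from the construction. Part (c) follows from Theorem \ref{T1} and \eqref{known}, since the weights there have type $(\varpi,0)$. We prove (b) and (d) in two steps.

\step1 We recover $\s$ from $\nu^\s$. If $i$ is bound, then $y_i=y_{i+1}$ almost surely under every $\nu_K^\s$, and hence under $\nu^\s$. Let $i$ be free, and let $T_a$ raise the first $i$ coordinates by $a$. Fix $M$ and consider $y\in\X$ with $\|y-\gamma\|\leq M$. For large $K$ and $a\in[0,1]$, applying $T_a$ multiplies the density of $\nu_K^\s$ by $e^{-s_ia}I_K(a,y)$, where
\[
I_K(a,y)=\exp\Big(\sum_{m\leq i}\int_{y_m}^{y_m+a}\Gamma_K(x,y)\,dx\Big),\qquad\Gamma_K(x,y)=F_R(x)+\sum_{j=i+1}^K\frac1{x-y_j}.
\]
We have $2\sqrt R/\pi=\sum_{j\leq K}e_j$ with $e_j=\frac2\pi(|\gamma_j|^{1/2}-|\gamma_{j-1}|^{1/2})=|\gamma_j|^{-1}+O(j^{-5/3})$. For bounded $x$ and large $j$, we also have $(x-y_j)^{-1}=|\gamma_j|^{-1}+O(j^{-4/3})$. Thus $\Gamma_K$ is bounded below, and it converges uniformly for $y_{i+1}<x\leq M+1$ to a limit that does not involve $\s$. Let $I$ be the corresponding limit of $I_K$.

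The lower bound, applied to the disjoint translates by $a=\epsilon,2\epsilon,\dots$, shows that
\[
\nu_K^\s\big(y_i-y_{i+1}<\epsilon,\ \|y-\gamma\|<M\big)\leq C(M)\epsilon.
\]
The set is open, so the same bound holds for $\nu^\s$. Hence $y_i>y_{i+1}$ almost surely, and $\nu^\s$ determines which indices are free.

Next take a bounded continuous $\varphi\geq0$ on $\gamma+c_0$, supported where $\|y-\gamma\|\leq M$ and $y_i-y_{i+1}\geq\epsilon$, with $\int\varphi\,d\nu^\s>0$. Changing variables under $\nu_K^\s$ and letting $K\to\infty$ gives
\[
\int\varphi(T_{-1}y)\,\nu^\s(dy)=e^{-s_i}\int\varphi(y)I(1,y)\,\nu^\s(dy).
\]
This determines $s_i$ and proves (b).

\step2 Let $\s=(\infty,\dots,\infty,0)$ have period $k$, and let $\beta=k^2$. Let $\xi_1>\dots>\xi_M$ have density proportional to $\prod_{a<b}(\xi_a-\xi_b)^\beta\prod_ae^{-\beta M\xi_a^2/4}$. We use two facts about this Gaussian $\beta$-ensemble.
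\begin{itemize}
\item By \cite[Theorem 1.1]{RRV}, $(M^{2/3}(\xi_a-2))_{a\geq1}$ converges to $(-\Lambda^\beta_{a-1})_{a\geq1}$ in finite-dimensional distributions.
\item By \cite[Theorem 2.4]{BEY}, for each $\epsilon>0$, with probability tending to one every $\xi_a$ is within $M^{-2/3+\epsilon}\min(a,M+1-a)^{-1/3}$ of the corresponding quantile of the semicircle law on $[-2,2]$.
\end{itemize}
Put $N=kM$ and $y_i=N^{2/3}(\xi_{\lceil i/k\rceil}-2)$. In these coordinates the semicircle density and the external force on each $y_i$ are
\[
\rho_N(t)=\frac{\sqrt t}\pi\big(1-tN^{-2/3}/4\big)_+^{1/2},\qquad E(x)=-N^{1/3}-\tfrac12xN^{-1/3},
\]
and $\int\rho_N(t)t^{-1}dt=N^{1/3}$. By the second fact, with probability tending to one the hypotheses of Lemma \ref{Field} hold and $y_1\leq K^3$.

Condition on $y_{K+1},\dots,y_N$ and on $y_1\leq K^3$. Each pair of clusters contributes $k^2=\beta$ factors to $J$. So the top $K/k$ points have density proportional to $J(z,0,0)\prod_{i\leq K}w(z_{\alpha(i)})$, with $w$ as in Step 3 of Proposition \ref{Compare} and $\eta=0$. Apply the coupling in that step on the lattice $(\varepsilon/L)\Z$, and let $L\to\infty$. This couples the conditional law of $[y]_K$ with $\nu_K^\s$ within distance $\varepsilon$. Hence $[y]_K\Rightarrow\nu^\s$. The first fact identifies the finite-dimensional marginals of $\nu^\s$ and proves (d). \qed

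\section{Curves that leave the edge}\label{S5}

In this section we prove Theorem \ref{T3} and Corollary \ref{Cor}. Recall that Proposition \ref{Rigid} applies to the weights in both statements.

\subsection{Proof of Theorem \ref{T3}}

If $j=0$, the weight is short-range of type $\s$ and Theorem \ref{T1} applies. We assume $j\geq1$ and proceed in three steps.

\step1 We show that $x_j>(\sbb+\vartheta)N$ with probability tending to one, for small $\vartheta>0$. Let $\Delta=\min_{0\leq i<j}(S_i-S_j)>0$. Suppose that the conclusions of Proposition \ref{Rigid} hold and $x_j\leq(\sbb+\vartheta)N$. One of the $j$ intervals $((\sbb+m\vartheta)N,(\sbb+(m+1)\vartheta)N]$, $1\leq m\leq j$, contains no particle. Take the lowest such interval, and let $x_{i+1}$ be the highest particle below it, so that $i<j$.

Raise $x_{i+1},\dots,x_j$ by $e=\lfloor\vartheta N/2\rfloor$. This lowers $\mathcal E$ by at least $\Delta e-C$. We have $x_j\geq\sa N$ by rigidity, and $|V'|\leq C\sqrt\vartheta$ on $[\sa,\sbb+(j+1)\vartheta]$. By \eqref{potential}, the logarithm of the products in \eqref{gas} decreases by at most $C\sqrt\vartheta\,e+C\log N$. For small $\vartheta$, the probability of the configuration is thus multiplied by at least $\exp(\Delta e/2)$. The move is injective for each $i$. So the configurations under consideration have total probability at most $j\exp(-\Delta e/2)$, which proves the claim.

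\step2 Condition on $x_1,\dots,x_j$ with $x_j>(\sbb+\vartheta)N$, and put $N'=N-j$. The partition $\lambda'=(\lambda^0_{j+1},\dots,\lambda^0_N)$ has particles $x_{j+1},\dots,x_N$. Replacing $N$ by $N'$ changes the discrepancy by $O(1)$ and does not affect the scaling limit.

Since $g_j=\lambda^0_j-\sum_{i>j}g_i$, the law of $\lambda'$ has the form \eqref{gas} with $\psi_i'(g)=(S_{i+j}-S_j)g$, which is of type $\s$, and with two extra factors. The first consists of at most $r$ further $u$-terms. The second is the log-concave one-particle weight $\prod_{a\leq j}(x_a-x)_+$. In edge coordinates it adds to $E$ a non-increasing function that is $O(N^{-2/3})$ on $[-2K^3,2K^3]$.

The proof of Proposition \ref{Compare} uses $E$ only through Lemma \ref{Field} and the concavity of $\Phi$. It uses the $u$-terms only through their boundedness, \eqref{short} and the number of terms in which each gap occurs. So that proof applies here. As in the proof of Theorem \ref{T1}, the $N'$-particle chain started from $\lambda'$ converges to $\A^\s$ after scaling.

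\step3 We show that the top $j$ curves do not affect this limit. Fix $t>0$ and let $M=\lceil tN^{2/3}/f_q\rceil$. Let $P^+$ be the law of the first $M$ steps of the $N'$-particle chain started from $\lambda'$. Let $P^-$ be the same law with $q^2$ replaced by $q^2e^{-2j/(\vartheta N)}$ in \eqref{kernel}.

Their likelihood ratio depends only on the total displacement of the particles. The normalization of \eqref{kernel} shows that under either law this displacement is distributed as a sum of $N'M$ independent geometric variables. The squared Hellinger distance is therefore $O(N'M/N^2)=o(1)$. Let $\tilde P^-$ be $P^-$ conditioned on all particles staying below $(\sbb+\vartheta/2)N$. By Step 2 this event has probability tending to one. So the total variation distance between $\tilde P^-$ and $P^+$ tends to zero in probability.

Given $\lambda^0$ and the top $j$ curves, the actual law $P$ of the lower curves is $P^+$ multiplied by $\prod_{a\leq j<b}(x_a^M-x_b^M)_+$ and by the ceiling that curve $j$ imposes. Here $x^M$ denotes the particles at time $M$. The law $P^+$ is log-supermodular, and all the extra factors are non-increasing functions of single coordinates. Particles only move up, so below $(\sbb+\vartheta/2)N$ the ceiling is inactive and
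\[
\frac d{dx}\sum_{a\leq j}\log(x_a^M-x)\geq-\frac{2j}{\vartheta N}.
\]
Hence $\tilde P^-\preceq P\preceq P^+$. By Lemma \ref{Coupling}, the lower curves lie between two ensembles that both converge to $\A^\s$ on $[0,t]$. Any joint limit of these two ensembles is ordered and has equal marginals, so its two components coincide. The lower curves therefore converge to $\A^\s$ as well. \qed

\subsection{Proof of Corollary \ref{Cor}}

The statements about $\A^N$ follow from Theorems \ref{T1}, \ref{T2}(c) and \ref{T3}. In the last of these, $c\in(1,1/q)$ gives $j=1$ and $\s=(\infty,0)$. For $u_i\equiv0$, the limit \eqref{BM} is \cite[Theorem 1.11]{DDY}, and we transfer it to general $u_i$.

On $(\sbb,\infty)$ the function $V'$ decreases from $0$ to $\log q$, with $V''<0$. Let $x_c>\sbb$ solve $V'(x_c)=-\log c$, and take $\vartheta<x_c-\sbb$ small. With probability tending to one, $X$ is rigid, $x_1>(\sbb+\vartheta)N$ and $x_2\leq(\sbb+\vartheta/2)N$. Condition on such $x_2,\dots,x_N$ and on $x_1>(\sbb+\vartheta)N$. By \eqref{short}, the weight of $x_1=x$ is proportional to $(cq)^x\prod_{i\geq2}(x-x_i)$, up to a uniform factor $1+o(1)$. This function is log-concave, and by rigidity its logarithmic derivative is
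\[
\log c+V'(x/N)+O(N^{-1}\log^3N).
\]
Laplace's method shows that $N^{-1/2}(x_1-x_cN)$ converges to a centered Gaussian variable of variance $1/|V''(x_c)|$, whatever the $u_i$ are.

We can thus couple $\lambda^0$ with the boundary partition $\tilde\lambda^0$ of the model with $u_i\equiv0$ so that $|\lambda_1^0-\tilde\lambda_1^0|=o(N^{1/2})$ in probability. By Step 2 above and \eqref{Lip}, the remaining parts differ uniformly by $O(\ell)$ in probability. Lemma \ref{Contract} then gives $\sup_t|\lambda_1^t-\tilde\lambda_1^t|=o(N^{1/2})$ in probability, and \eqref{BM} follows. \qed

\end{document}
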